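\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\BC}{{\mathbb C}}
\nc{\BZ}{{\mathbb Z}}
\nc{\BQ}{{\mathbb Q}}
\nc{\fg}{{\mathfrak g}}
\nc{\fh}{{\mathfrak h}}
\nc{\fn}{{\mathfrak n}}
\nc{\fp}{{\mathfrak p}}
\nc{\fk}{{\mathfrak k}}
\nc{\fv}{{\mathfrak v}}
\nc{\fz}{{\mathfrak z}}
\nc{\fZ}{{\mathfrak Z}}
\nc{\hg}{\hat{\mathfrak g}}
\nc{\hh}{\hat{\mathfrak h}}
\nc{\cg}{\check{\mathfrak g}}
\nc{\cb}{\check{\mathfrak b}}
\nc{\cn}{\check{\mathfrak n}}
\nc{\ct}{\check{\mathfrak h}}
\nc{\F}{{\mathcal F}}
\nc{\CC}{{\mathcal C}}
\nc{\CH}{{\mathcal H}}
\nc{\CK}{{\mathcal K}}
\nc{\CM}{{\mathcal M}}
\nc{\CO}{{\mathcal O}}
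\nc{\CS}{{\mathcal S}}
\nc{\CT}{{\mathcal T}}
\nc{\bs}{{\mathbf s}}
\nc{\Fl}{\on{Fl}}
\nc{\Hom}{\on{Hom}}
\nc{\IC}{\on{IC}}
\nc{\ad}{\on{ad}}
\nc{\amp}{\on{amp}}
\nc{\cd}{\on{cd}}
\nc{\la}{\lambda}
\nc{\oM}{\overline{M}}
\nc{\wt}{\widetilde}

\begin{document}

\title[D-modules on partial affine flag varieties]
{Cohomology of D-modules on partial affine flag varieties at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

\ssec{}

Throughout, $\fg$ is a simple complex Lie algebra of rank $r$, and $\hg$ is its untwisted affine Kac-Moody algebra. Global sections of a twisted D-module on the affine Grassmannian form a $\hg$-module. The main theorem of Frenkel and Gaitsgory in \cite{FG1} says that at the critical level the resulting functor is exact. They also show that it is faithful, and they point out that exactness is lost on the affine flag variety. In this paper we determine the cohomological dimension of this functor for every partial affine flag variety and every twisting of critical level.

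Let $\hat G$ be the Kac-Moody group of $\hg$, let $I$ be its Iwahori subgroup, and let $P\supset I$ be a parahoric subgroup. Put $\Fl_P=\hat G/P$. A weight $\la\in\hh^*$ is called {\em $P$-dominant} if it is the highest weight of a finite-dimensional irreducible $\fp$-module $E_\la$. Let $M_P(\la)=\on{Ind}_\fp^{\hg}E_\la$.

Write $E_\la=\BC_{\la'}\otimes E'$, where $\la'$ is a character of $\fp$ and $E'$ is an algebraic representation of $P$. Then $\la'$ defines a category $\on{D}_\la(\Fl_P)\text{--}\on{mod}$ of twisted right D-modules, and $E'$ defines a vector bundle ${\mathcal E}'$. We study the functor
$$\Gamma^\la:\on{D}_\la(\Fl_P)\text{--}\on{mod}\to\hg\text{--}\on{mod},
\qquad \F\mapsto\Gamma(\Fl_P,\F\otimes{\mathcal E}'),$$
normalized so that the delta-function $\delta_1$ goes to $M_P(\la)$. Up to equivalence it does not depend on the choice of $\la'$. When $\dim E_\la=1$ it is the ordinary functor of global sections. Set
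$$\cd(P,\la)=\sup\{i\mid R^i\Gamma^\la\neq 0\}.$$
No equivariance or holonomicity is imposed on the D-modules. Since $\Fl_P$ is infinite-dimensional, it is not clear in advance that this number is finite.

The answer involves the Langlands dual Lie algebra $\cg$. Let $\bar\la\in\fh^*=\ct$ be the finite part of $\la$, and let $p_{-1}\in\cg$ be the sum of the negative simple root vectors. The element $X_\la=p_{-1}-(\bar\la+\rho)$ is regular, and we define
$$a_n(\la)=\dim\ker(\ad X_\la-n),\qquad a(\la)=\sum_{n=1}^\infty a_n(\la).$$

\begin{thm}\label{main}
For every parahoric subgroup $P$ and every $P$-dominant weight $\la$ of critical level,
$$\cd(P,\la)=a(\la)-\dim P/I.$$
In particular, $\Gamma^\la$ is exact if and only if $a(\la)=\dim P/I$.
\end{thm}

The centralizer of $\exp(2\pi iX_\la)$ has dimension $r+2a(\la)$. By Steinberg's formula \cite{St}, $a(\la)$ is therefore the dimension of the Springer fiber of this element. Up to inversion, this element is the monodromy of the oper by which the center acts on the simple module $L(\la)$.

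Let $\Phi$ be the root system of $\fg$, and let $\Phi_\la=\{\alpha\in\Phi\mid\langle\bar\la,\check\alpha\rangle\in\BZ\}$. Let $\Phi_P\subset\Phi_\la$ be the set of finite parts of the roots of the Levi subgroup of $P$.

\begin{thm}\label{faithful}
For $P$ and $\la$ as in Theorem \ref{main}, the functor $\Gamma^\la$ is exact and faithful if and only if $\Phi_\la=\Phi_P$.
\end{thm}

\ssec{}

Here are some special cases.

\smallskip

\noindent (1) If $\bar\la+\rho$ is regular, then $\cd(P,\la)=\frac12(|\Phi_\la|-|\Phi_P|)$. On the affine Grassmannian this is $0$, which for $\bar\la=0$ is the theorem of \cite{FG1}. On the affine flag variety, with the usual critical twisting, the cohomological dimension is exactly $|\Phi^+|$.

\smallskip

\noindent (2) For $P=I$, the functor is exact if and only if none of the numbers $\langle\bar\la+\rho,\check\alpha\rangle$ is a non-zero integer. This includes $\bar\la=-\rho$.

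\smallskip

\noindent (3) Let $\fg={\mathfrak{sl}}_n$, let $\bar\la$ be integral, and let $m_1,m_2,\dots$ be the multiplicities of the distinct coordinates of $\bar\la+\rho$. Then $a(\la)=\sum_{i<j}\min(m_i,m_j)$.

\smallskip

\noindent (4) The twisting in \cite{FG1} is the one by half-densities: $\la+\hat\rho$ is the half-sum of the positive roots of the Levi subgroup. For other parahoric subgroups this twisting need not give an exact functor. For $\fg={\mathfrak{so}}_8$ and a Levi subgroup of type $A_2$, the weight $\bar\la+\rho$ is conjugate to $(1,1,0,0)$. Then $a_1=3$, $a_2=1$ and $\dim P/I=3$, so the cohomological dimension is $1$.

\ssec{}

Exactness for anti-dominant twistings at non-critical levels is due to Beilinson and Drinfeld \cite{BD}, Theorem 7.15.8. At the critical level, Chen and Fortuna \cite{CF} extended the theorem of \cite{FG1} to all dominant integral $\bar\la$, still on the affine Grassmannian.

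In another direction, Frenkel and Gaitsgory conjectured in \cite{FG2} that global sections identify Hecke eigensheaves on the Grassmannian with modules having regular central character. They proved the Iwahori-equivariant case in \cite{FG3}, and Raskin and Yang \cite{RY} proved the conjecture in general. The affine flag variety, with $\bar\la=0$, is studied in \cite{FG4}, where the failure of exactness leads to derived categories and a new t-structure. These results concern regular integral twistings. Theorem \ref{main} measures the failure of exactness for the usual t-structure, and it covers singular and non-integral twistings as well. Its proof does not use the exactness theorems just mentioned.

At non-critical levels we do not obtain a closed formula for $\cd(P,\la)$. We do decide exactness at positive levels, which gives the complete list of levels at which the functor of \cite{FG1} is exact (Corollary \ref{all levels}).

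\ssec{}

The proof of Theorem \ref{main} has three steps.

First, we show that $\cd(P,\la)$ can be computed on Iwahori-equivariant D-modules. The argument is a descent along Moy-Prasad filtrations \cite{MP}; the idea of using them for localization is taken from \cite{RY}. The problem then becomes one about Arkhipov's twisting functors on the category $\CO$.

Second, we solve that problem for restricted Verma modules. For the upper bound we divide central elements by the deviation from the critical level, as in the renormalized enveloping algebra of \cite{BD} and \cite{FG1}. This shows that all but $a(\la)$ of the generators of the negative part of the center form a regular sequence on any twisted Verma module. The lower bound comes from a fiber of the Miura map of dimension at least $a(\la)$.

Third, we pass to arbitrary modules. We prove that at the critical level any two simple modules with the same central character can be obtained from one another by twisting functors and quotients. We deduce that every simple module embeds into a restricted Verma module. This step is in the spirit of Irving's work \cite{Ir} on socles of parabolic Verma modules.

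\ssec{Contents}

Sect.~\ref{reduction} contains the reduction to equivariant D-modules, and Sect.~\ref{noncritical} treats non-critical levels. In Sect.~\ref{category O} we collect what is needed about the category $\CO$ at the critical level. In Sect.~\ref{sections} we deduce Theorem \ref{main} from Theorems \ref{restricted} and \ref{simples}, which are proved in Sects.~\ref{proof restricted} and \ref{proof simples}. Theorem \ref{faithful} is proved in Sect.~\ref{faithfulness}.

\ssec{Conventions}

We fix $\fg=\fn^-\oplus\fh\oplus\fn$. The algebra $\hg$ is $\fg((t))$ extended by the central element and the loop rotation, and all $\hg$-modules are discrete. The group $\hat G$ is the corresponding extension of the simply connected loop group. (The Grassmannian of the adjoint group, used in \cite{FG1}, is a disjoint union of translates of ours.) We write $P^0$ for the pro-unipotent radical of $P$.

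The finite and affine Weyl groups are $W$ and $\hat W$, and $w\cdot\mu=w(\mu+\hat\rho)-\hat\rho$. The letter $s$ always denotes a simple reflection in $\hat W$, with simple root $\alpha_s$. The minimal positive imaginary root is $\delta$. A weight $\mu$ has critical level if $\mu+\hat\rho$ has level $0$. In that case
\begin{equation}\label{pairing}
\langle\mu+\hat\rho,\check\beta\rangle=\langle\bar\mu+\rho,\check\alpha\rangle
\quad\text{for every real root }\beta=\alpha+n\delta.
\end{equation}
Verma modules are denoted by $M(\mu)$, and contragredient duals by $N^\vee$.

For D-modules on ind-schemes and their convolution action on $\hg$-modules we follow \cite{BD}, Sects. 7.11 and 7.14, and \cite{FG2}, Sect. 22.

\section{Reduction to Iwahori-equivariant D-modules}\label{reduction}

\ssec{}

In this section the level is arbitrary. Write $H^i(\F)=R^i\Gamma^\la(\F)$. These functors commute with filtered colimits and vanish for $i>\dim\on{supp}\F$. Every D-module is a union of coherent ones. A coherent D-module is Noetherian, and it is a quotient of an induced D-module $\CK\otimes D$, where $\CK$ is a coherent sheaf with the same support. We have
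\begin{equation}\label{induced}
R\Gamma^\la(\CK\otimes D)\simeq R\Gamma(\Fl_P,\CK\otimes\CM),
\end{equation}
where $\CM$ is the bundle associated with the $P$-module $M_P(\la)\otimes\BC_{-\la'}$.

\begin{lem}\label{fg}
If $\F$ is coherent, the top non-zero module $H^i(\F)$ is finitely generated over $\hg$.
\end{lem}

\begin{proof}
Call a bounded complex $C$ of $\hg$-modules {\em small} if, for each $k$, the functor $\Hom(C,-[k])$ commutes with filtered colimits of modules. A module induced from a finite-dimensional representation of a congruence subalgebra $\fk$ is small.

Given $\CK$, choose $\fk$ contained in the stabilizer $\fp_y$ of every point $y$ of its scheme-theoretic support. The relative Chevalley complex of $(\fp_y,\fk)$ gives a finite resolution of $\CK\otimes\CM$ by sheaves $\on{Ind}_\fk^{\hg}\CK'$ with $\CK'$ coherent. The support is projective, so \eqref{induced} is small. Now $\F$ has a left resolution by induced D-modules supported on $\on{supp}\F$, and $R\Gamma^\la$ has bounded amplitude on such D-modules. Hence $R\Gamma^\la(\F)$ is small.

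Let $Q$ be its top cohomology, in degree $i$. The colimit of the modules $Q/Q'$, over finitely generated $Q'\subset Q$, is zero. So the map $R\Gamma^\la(\F)\to (Q/Q')[-i]$ vanishes for some $Q'$, and then $Q=Q'$.
\end{proof}

\begin{prop}\label{descent}
If $\cd(P,\la)\geq e$, then there is a coherent $I^0$-equivariant D-module $\F$ with $H^i(\F)\neq0$ for some $i\geq e$.
\end{prop}

\begin{proof}
For $x\in\fh_{\mathbb R}$ and a real or imaginary root $\beta=\alpha+n\delta$, put $\beta(x)=\alpha(x)+n$. Let $\fk_{x,c+}$ (for $c\geq0$) and $\fk_{x,c}$ (for $c>0$) be the closed spans of the root spaces with $\beta(x)>c$ and $\beta(x)\geq c$, respectively. They are the Lie algebras of normal pro-unipotent subgroups $K_{x,c+}$ and $K_{x,c}$ of the parahoric subgroup $P_x$. The quotient $\fk_{x,c}/\fk_{x,c+}$ is abelian.

Let $\Sigma$ be the set of pairs $(x,c)$ for which some coherent $K_{x,c+}$-equivariant D-module has non-zero cohomology in a degree $\geq e$. It is non-empty, because a coherent D-module is equivariant for some congruence subgroup. It is $\hat W$-invariant. It is closed, because $\fk_{x,c+}\subset\fk_{x',c'+}$ for all $(x',c')$ near $(x,c)$. Hence there is a pair $(x,c)\in\Sigma$ with $c$ minimal and $x$ in the closed fundamental alcove. Then $I\subset P_x$.

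Choose a $P_x$-stable projective subvariety $Y$ containing the support of a D-module as in the definition of $\Sigma$. Let $\CC$ be the Serre subcategory of $K_{x,c+}$-equivariant D-modules supported on $Y$. Let $i\geq e$ be maximal such that $H^i\neq0$ on $\CC$. Then $H^i$ is right exact on $\CC$.

\medskip

We first produce an object of $\CC$ with additional symmetry. Fix an equivariant ample line bundle $\CO(1)$. The D-module $\F_n=\CO_Y(-n)\otimes D$ is weakly $P_x$-equivariant. Subtracting the action of $\fp_x$ by differential operators from the derivative of the group action gives an action $\sigma$ of $\fp_x$ by D-module endomorphisms. The quotient
$$\wt\F_n=\F_n/\sigma(\fk_{x,c+})\F_n$$
lies in $\CC$ and is still weakly $P_x$-equivariant.

For $0\neq\F\in\CC$ and $n\gg0$, the space $\Hom(\F_n,\F)=\Hom_\CO(\CO_Y(-n),\F)$ is a non-zero algebraic representation of $K_{x,c+}$. It has a non-zero invariant vector, which gives a non-zero map $\wt\F_n\to\F$. Thus every coherent object of $\CC$ has a finite filtration by quotients of the $\wt\F_n$. Consequently, for one of them, say $\wt\F$, we have $Q:=H^i(\wt\F)\neq0$.

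The $\hg$-module $Q$ is finitely generated by Lemma \ref{fg}, and $\sigma$ acts on it by $\hg$-endomorphisms. It has countable dimension, so Schur's lemma applies to the simple quotients considered below.

\medskip

Suppose that $c>0$, and let $\fv=\fk_{x,c}/\fk_{x,c+}$. The module $Q$ has a simple quotient over $U(\hg)\otimes\on{Sym}\fv$, on which $\sigma(\fv)$ acts by a character $\psi$. Put $\F'=\wt\F/(\sigma-\psi)(\fv)\wt\F$. By right exactness, $H^i(\F')\neq0$.

Choose a point where the $!$-fiber of $\F'$ is non-zero. After translating $\F'$ and $\psi$ by an element of $P_x$, we may assume that this point is $wP$ with $w\in\hat W$. The pro-unipotent group $K_{x,c}\cap wI^0w^{-1}$ acts algebraically on the fiber, and its Lie algebra acts by $\psi$. So $\psi$ vanishes on this Lie algebra.

Choose $z$ with $K_{z,0+}=wI^0w^{-1}$, and put $y=(1-\epsilon)x+\epsilon z$ and $c'=(1-\epsilon)c$. Then
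$$\beta(y)-c'=(\beta(x)-c)+\epsilon\,(\beta(z)-\beta(x)+c).$$
The numbers $\beta(x)$ form a discrete set, and the last bracket is bounded. So, for small $\epsilon>0$, the inequality $\beta(y)>c'$ implies that either $\beta(x)>c$, or $\beta(x)=c$ and $\beta(z)>0$. Hence $\fk_{y,c'+}\subset\fk_{x,c}$, and $\psi$ vanishes on it. This means that $\F'$ is $K_{y,c'+}$-equivariant, contradicting the minimality of $c$.

\medskip

Thus $c=0$, and $\sigma$ is an action of the Lie algebra $\fg_x$ of the Levi subgroup $G_x$ of $P_x$. Let $Q'$ be a simple quotient of $Q$ over $U(\hg)\otimes U(\fg_x)$. Regard it as a $\fg_x$-module via $\sigma$. It has a central character, and it inherits from $Q$ a compatible algebraic action of $G_x$.

By \cite{BB}, for a suitable twisting $Q'$ is the space of global sections of its localization on the flag variety of $G_x$. This localization is therefore a non-zero $G_x$-equivariant quasi-coherent sheaf, so all its fibers are non-zero. Hence $Q'$ has non-zero coinvariants for every maximal nilpotent subalgebra of $\fg_x$. By right exactness, the $I^0$-equivariant D-module $\wt\F/\sigma(\on{Lie}I^0)\wt\F$ has $H^i\neq0$.
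\end{proof}

\ssec{}\label{Hecke}

By an {\em Iwahori module} we mean an $I^0$-integrable $\hg$-module on which $\hh$ acts semisimply. Let $\CH$ be the bounded derived category of coherent D-modules on $I\backslash\hat G/I$, twisted on both sides by elements of $\hh^*$ modulo the weight lattice. It acts by convolution on the equivariant derived category of Iwahori modules. The twistings are dictated by the weights of the module acted on, and we omit them from the notation. We call $s$ {\em integral} if the twisting pairs integrally with $\check\alpha_s$.

Let $j_{w,!}$ and $j_{w,*}$ be the standard and costandard objects. We use the following familiar properties.

\smallskip

\noindent (a) We have $j_{w,*}\star j_{w',*}\simeq j_{ww',*}$ when the lengths add, and $j_{w,!}$ is inverse to $j_{w^{-1},*}$.

\smallskip

\noindent (b) Every object of $\CH^{\leq0}$ is an iterated extension of objects $j_{w,!}[k]$ with $k\geq0$, and $\CH^{\leq0}\star j_{s,*}\subset\CH^{\leq0}$.

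\smallskip

\noindent (c) If $s$ is not integral, then $j_{s,!}\simeq j_{s,*}$, and convolution with this object is t-exact.

\smallskip

\noindent (d) If $s$ is integral, there are exact sequences
$$0\to\delta_1\to j_{s,!}\to\IC_s\to0,\qquad 0\to\IC_s\to j_{s,*}\to\delta_1\to0.$$
The cohomology modules of $\IC_s\star N$ are {\em $s$-integrable}, i.e., integrable for the ${\mathfrak{sl}}_2$ attached to $\alpha_s$. Also, $j_{s,!}\star j_{s,!}$ is an iterated extension of $j_{s,!}$, $j_{s,!}[-1]$ and $\delta_1$, as one sees from its stalks.

\smallskip

For an Iwahori module $N$ put
\begin{align*}
\amp(N)&=\sup\{i\mid H^i(\F\star N)\neq0\text{ for some }\F\in\CH^{\leq0}\}\\
&=\sup\{i\mid H^i(j_{w,!}\star N)\neq0\text{ for some }w\in\hat W\}.
\end{align*}
The two expressions agree by (b).

\begin{cor}\label{cd amp}
At any level, $\cd(P,\la)=\amp(M_P(\la))-\dim P/I$.
\end{cor}

\begin{proof}
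Let $\ell=\dim P/I$, and let $\pi:\Fl_I\to\Fl_P$ be the projection. Since $R\Gamma^\la$ commutes with convolution, $\F\star M_P(\la)\simeq R\Gamma^\la(\pi_*\F)$. The functor $\pi_*$ raises degrees by at most $\ell$, so $\amp(M_P(\la))\leq\cd(P,\la)+\ell$.

Conversely, let $\cd(P,\la)\geq e$. Coherent $I^0$-equivariant D-modules have finite length. So by Proposition \ref{descent} there is a simple one, $\F$, whose top cohomology is in a degree $i\geq e$. It is $I$-equivariant for a suitable twisting, and $\F'=\pi^!\F[-\ell]$ lies in the heart of $\CH$. The cohomology sheaves of $\pi_*\F'$ are sums of copies of $\F$, and the top one is $\F$, in degree $\ell$. Hence $H^{i+\ell}(\F'\star M_P(\la))\neq0$.
\end{proof}

\ssec{}\label{twisting}

Convolution with $j_{w,*}$ is the derived twisting functor of Arkhipov \cite{Ark}; see also \cite{AS,Ar}. Put $L_iT_wN=H^{-i}(j_{w,*}\star N)$ and $T_w=L_0T_w$. Let $\fn_w$ be the span of the root spaces of the negative roots $\beta$ with $w\beta>0$. The de Rham complex of the Schubert cell gives
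\begin{equation}\label{Chevalley}
L_iT_wN\simeq H_i(\fn_w,U(\fn_w)^*\otimes N)
\end{equation}
as vector spaces, where $U(\fn_w)^*$ is the graded dual. If $f$ is a root vector for $-\alpha_s$, then
\begin{equation}\label{rank one}
j_{s,*}\star N\simeq{}^s\bigl(N\to N[f^{-1}]\bigr),
\end{equation}
placed in degrees $-1,0$, with the action twisted by a lift of $s$.

Verma modules are acyclic for $T_w$, by \eqref{Chevalley}. By \eqref{rank one}, $T_sM(\mu)$ is parabolically induced from the dual Verma module over ${\mathfrak{sl}}_2$ with highest weight $s\cdot\mu$. So it has the character of $M(s\cdot\mu)$, and
\begin{equation}\label{Verma}
\begin{aligned}
&T_sM(\mu)\simeq M(s\cdot\mu)&&\text{if }\langle\mu+\hat\rho,\check\alpha_s\rangle\notin\BZ^{<0},\\
&T_sM(\mu)\twoheadrightarrow M(\mu)&&\text{otherwise.}
\end{aligned}
\end{equation}

\section{The case of non-critical levels}\label{noncritical}

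\ssec{}

We normalize the level $k$ so that its critical value is $-\check h$, and call $k$ positive if $k+\check h\in\BQ^{>0}$. The first assertion of the next proposition is a standard consequence of the ind-affineness of the loop group.

\begin{prop}\label{positive}
If $M_P(\la)$ is irreducible, then $\Gamma^\la$ is exact. At positive level the converse holds.
\end{prop}

\begin{proof}
Let $G_P$ be the Levi subgroup of $P$, and let $N=M_P(\la)$. If $N$ is irreducible, then $N\simeq N^\vee$, so $N\otimes\BC_{-\la'}$ is coinduced from $G_P$ to $P$. Hence $\CM$ is the direct image of a vector bundle on the ind-affine ind-scheme $\hat G/G_P$. By \eqref{induced}, induced D-modules are acyclic. Descending induction on $i$, with the support fixed, gives $H^i=0$ for all $i>0$.

Now let the level be positive and $\Gamma^\la$ exact, so that $\amp(N)=\ell:=\dim P/I$. Any weight of this level has the form $\mu=w\cdot\mu^+$, where $\mu^++\hat\rho$ has dominant real part. By \eqref{Verma}, $M(\mu)\simeq j_{w,*}\star M(\mu^+)$. The weight $\mu^+$ is the greatest in its linkage class, so $M(\mu^+)$ is a projective Iwahori module \cite{KK,DGK}. Therefore
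$$H^i(I^0,N)_\mu=\on{Ext}^i(M(\mu),N)=\Hom\bigl(M(\mu^+),H^i(j_{w^{-1},!}\star N)\bigr)=0\quad\text{for }i>\ell.$$
Since $G_P$ is reductive, $H^\ell(I^0/P^0,H^1(P^0,N))$ is a direct summand of $H^{\ell+1}(I^0,N)$. Hence $H^1(P^0,N)=0$, and $N$ is cofree over $P^0$. Comparing characters gives $N^{P^0}=E_\la$, so $N$ is irreducible.
\end{proof}

Let $m\in\{1,2,3\}$ be the ratio of the squared lengths of long and short roots. By \cite{GK}, Theorem 0.2.1, the vacuum module is reducible exactly when $m(k+\check h)\in\BQ^{\geq0}\setminus\{1,\frac12,\frac13,\dots\}$. Proposition \ref{positive}, together with exactness at the critical level, now gives:

\begin{cor}\label{all levels}
The functor of global sections on the affine Grassmannian at level $k$ fails to be exact if and only if $m(k+\check h)\in\BQ^{>0}\setminus\{1,\frac12,\frac13,\dots\}$.
\end{cor}

In particular, the remark in the introduction of \cite{FG1} that exactness fails at positive levels has exceptions, namely the levels with $m(k+\check h)=1/n$.

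\section{The category $\CO$ at the critical level}\label{category O}

\ssec{}

From now on $\la$ has critical level. Let $\Lambda$ be the set of weights $\mu$ of critical level with $\bar\mu\in W\cdot\bar\la$. Let $\CO_\Lambda$ be the category of Iwahori modules with the following properties: the weight spaces are finite-dimensional, the weights are bounded above by finitely many weights, and all simple subquotients have the form $L(\mu)$ with $\mu\in\Lambda$.

By \cite{KK}, this category contains $M(\mu)$ for $\mu\in\Lambda$, and hence $M_P(\la)$. It is stable under duality, and under {\em shifts}, i.e., tensor products with the one-dimensional modules $L(c\delta)$, $c\in\BC$.

Put $q=e^{-\delta}$. Let $R$ be the ring of formal sums $\sum_{c\in\BC}n_cq^c$, $n_c\in\BZ$, supported on a finite union of sets $c_0+\BZ^{\geq0}$. It is a domain. The characters $[N]$ of objects of $\CO_\Lambda$ span a free $R$-module ${\mathsf K}$ of finite rank. Both $\{[M(\mu)]\}$ and $\{[L(\mu)]\}$ are bases, where $\mu$ runs over representatives of $\Lambda/\BC\delta$. The group $\hat W$ acts $R$-linearly on ${\mathsf K}$ by $w[M(\mu)]=[M(w\cdot\mu)]$.

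\begin{lem}\label{T}
Let $N,N'\in\CO_\Lambda$.

\smallskip

\noindent{\em (1)} The module $L_1T_sN$ is isomorphic to the maximal $s$-integrable submodule of $N$, and $[T_sN]-[L_1T_sN]=s[N]$. The functors $L_iT_w$ preserve $\CO_\Lambda$, and $T_w$ preserves finite generation.

\smallskip

\noindent{\em (2)} $\Hom(T_sN,N'^\vee)\simeq\Hom(N,(T_sN')^\vee)$.

\smallskip

\noindent{\em (3)} $\amp(N^\vee)=\sup\{i\mid H_i(\fn_w,N)\neq0\text{ for some }w\}$. For each $w$, the top non-zero degrees of $H_\bullet(\fn_w,N)$ and $L_\bullet T_wN$ coincide.

\smallskip

\noindent{\em (4)} If $H_i(\fn_w,N)\neq0$, then $H_i(\fn_w,L)\neq0$ for some simple $L\in\CO_\Lambda$.
\end{lem}

\begin{proof}
(1) The first claim follows from \eqref{rank one}. Call the sum of the weight spaces over a coset of $\BZ\alpha_s$ an $s$-string. Only finitely many $M(\mu)$, with $\mu\in\Lambda$ below a given weight, meet a given string. So every string of $N$ has finite length over ${\mathfrak{sl}}_2$. Since \eqref{rank one} acts string by string, the character formula follows from the case of Verma modules. It implies that $T_sN\in\CO_\Lambda$. Finite generation follows from right exactness and the description of $T_sM(\mu)$. For general $w$, use Sect.~\ref{Hecke}(a).

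(2) This is proved as in \cite{AS}. Let $U$ be the enveloping algebra of the polynomial form of $\hg$, and let $\tau$ be the Chevalley anti-involution composed with a lift of $s$. The left-hand side is dual to $N'\otimes_U(U[f^{-1}]/U)\otimes_UN$, where $N'$ is a right module via $\tau$. Since $\tau(f)=-f$, the map $\tau$ extends to $U[f^{-1}]$. It interchanges the roles of $N$ and $N'$, up to an immaterial change of the lift of $s$. This argument applies to any Iwahori module $N$.

(3) By (2) and adjunction, $H^0(j_{s,!}\star N^\vee)\simeq(T_sN)^\vee$. By Sect.~\ref{Hecke}(c),(d), the only other cohomology is $H^1$, which is an $s$-integrable quotient of $N^\vee$. It vanishes if $L_1T_sN=0$. By induction on the length, $j_{w,!}\star N^\vee\simeq(T_wN)^\vee$ whenever $N$ is acyclic for all twisting functors.

Every $N\in\CO_\Lambda$ is a quotient of such an object: take the summand of $\on{Ind}_{\on{Lie}I}^{\hg}N$ lying in $\CO_\Lambda$, which exists by \cite{DGK}. Using resolutions we get
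$$H^i(j_{w,!}\star N^\vee)\simeq(L_iT_wN)^\vee$$
for all $N$. Finally, the $\fn_w$-module $U(\fn_w)^*\otimes N$ has an increasing filtration with all successive quotients equal to $N$. So if $i$ is the top degree of $H_\bullet(\fn_w,N)$, then \eqref{Chevalley} vanishes above degree $i$, and contains $H_i(\fn_w,N)$ in degree $i$.

(4) A given weight space of the Chevalley complex involves finitely many weights of $N$. The module $N$ has a finite filtration whose subquotients either are simple or have none of these weights \cite{DGK}.
\end{proof}

\ssec{}

Let $\fZ$ be the center of the completed enveloping algebra of $[\hg,\hg]$ at the critical level. Deforming the level by $\hslash$ gives a Poisson bracket $\{z,y\}=\hslash^{-1}[\tilde z,\tilde y]\bmod\hslash$, where $\tilde z$ and $\tilde y$ are lifts. Let
$$\on{Op}=\{t\partial_t+p_{-1}+v(t)\mid v(t)\in\cb((t))\}/\check N((t))$$
be the space of opers on the punctured disc; the gauge action here is free. Let $\chi_\la$ be the class of $t\partial_t+X_\la$. It is fixed by dilations of $t$, and it depends only on $W\cdot\bar\la$.

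For $\mu\in\Lambda$, let $\pi_\mu$ be the algebra of functions on the space of series $v=\sum_{n\geq0}v_nt^n\in\ct[[t]]$ with $v_0=-\bar\mu-\rho$. The {\em Miura map} $\on{Spec}\pi_\mu\to\on{Op}$ sends $v$ to the class of $t\partial_t+p_{-1}+v$.

We call $\mu\in\Lambda$ {\em anti-dominant} if $\langle\bar\mu+\rho,\check\alpha\rangle\notin\BZ^{>0}$ for all $\alpha\in\Phi^+$. Note that only finite roots enter this condition.

Parts (1)--(3) of the next theorem are due to Feigin and Frenkel; see \cite{FF} and \cite{F}, Chapters 6 and 8 and Theorem 9.5.3. Part (4) is a special case of Arakawa and Fiebig \cite{AF}, Theorem 1.2(1).

\begin{thm}\label{known}
\hfill

\smallskip

\noindent{\em (1)} There is an isomorphism $\fZ\simeq\on{Fun}(\on{Op})$, compatible with dilations, which takes the Poisson bracket to a non-zero multiple of the Drinfeld-Sokolov bracket. Thus $\fZ$ is a completion of $\on{Sym}(\bigoplus_{n\in\BZ}\fz_n)$, where $\fz_n$ has dimension $r$ and weight $n\delta$.

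\smallskip

\noindent{\em (2)} There is a Wakimoto module ${\mathsf F}\otimes\pi_\mu$, where ${\mathsf F}$ is the graded Fock module of a $\beta\gamma$-system, in which $1\otimes1$ is a highest weight vector of weight $\mu$. The subalgebra $\fn((t))$ acts on the first factor only. For $h\in\fh$ and $n>0$, the element $h\otimes t^{-n}$ acts as the sum of an operator on the first factor and multiplication by $-\langle v_n,h\rangle$. The center acts on the second factor through the Miura map.

\smallskip

\noindent{\em (3)} The module $M(\mu)$ is free over $\fZ^-=\on{Sym}(\bigoplus_{n<0}\fz_n)$.

\smallskip

\noindent{\em (4)} Let $\oM(\mu)=M(\mu)\otimes_{\fZ^-}\BC$ be the restricted Verma module. If $\mu$ is anti-dominant, the kernel of $\oM(\mu)\to L(\mu)$ has no simple subquotient with anti-dominant highest weight.
\end{thm}

\ssec{}\label{center action}

Let $\mu\in\Lambda$. Central elements of positive weight kill $M(\mu)$. By (2), those of weight $0$ act by their value at $\chi_\la$.

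Lifts of simple reflections fix $\fZ$. So, by \eqref{rank one}, the functor $T_w$ takes the action of $z\in\fZ$ on $N$ to its action on $T_wN$. The two statements just made therefore hold for $T_wM(\mu)$ too. Applying $T_w$ to the Koszul resolution of $\oM(\mu)$ gives
\begin{equation}\label{Tor}
L_iT_w\oM(\mu)\simeq\on{Tor}_i^{\fZ^-}(T_wM(\mu),\BC).
\end{equation}
From \eqref{Verma} and Theorem \ref{known}(3) we now obtain
\begin{equation}\label{res Verma}
\begin{aligned}
&j_{s,*}\star\oM(\mu)\simeq\oM(s\cdot\mu)&&\text{if }\langle\mu+\hat\rho,\check\alpha_s\rangle\notin\BZ^{<0},\\
&T_s\oM(\mu)\twoheadrightarrow\oM(\mu)&&\text{otherwise.}
\end{aligned}
\end{equation}

\section{The functor of global sections at the critical level}\label{sections}

\ssec{}

We deduce Theorem \ref{main} from the following two statements. For a word $\bs=(s_1,\dots,s_k)$, not necessarily reduced, put $T_\bs=T_{s_1}\circ\dots\circ T_{s_k}$.

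\begin{thm}\label{restricted}
For all $\mu\in\Lambda$, $w\in\hat W$ and $i>a(\la)$ we have $H_i(\fn_w,\oM(\mu))=0$. For some $\mu\in\Lambda$ and $w\in\hat W$ we have $H_{a(\la)}(\fn_w,\oM(\mu))\neq0$.
\end{thm}

\begin{thm}\label{simples}
Let $L$ be a simple object of $\CO_\Lambda$.

\smallskip

\noindent{\em (1)} Every simple object of $\CO_\Lambda$ is, up to shift, a quotient of $T_\bs L$ for some word $\bs$.

\smallskip

\noindent{\em (2)} $L$ embeds into $\oM(\mu)$ for some $\mu\in\Lambda$.
\end{thm}

By Corollary \ref{cd amp}, Theorem \ref{main} is the case $N=M_P(\la)$ of the next result.

\begin{thm}\label{amplitude}
For every $N\in\CO_\Lambda$ we have $\amp(N)\leq a(\la)$. Equality holds if $N$ has a simple quotient.
\end{thm}

\begin{proof}
Write $a=a(\la)$. Fix $w$, and let $i\leq\dim\fn_w$ be maximal such that the functor $H_i(\fn_w,-)$ is non-zero on $\CO_\Lambda$. This functor is left exact, and by Lemma \ref{T}(4) it is non-zero on a simple module. By Theorem \ref{simples}(2) it is non-zero on some $\oM(\mu)$. Hence $i\leq a$, by Theorem \ref{restricted}. Lemma \ref{T}(3) now gives the inequality.

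It follows that $H^a(\F\star-)$ is right exact on $\CO_\Lambda$ for every $\F\in\CH^{\leq0}$, and that
$$H^a(\F\star T_sN)\simeq H^a(\F\star j_{s,*}\star N).$$
Let $\CS$ be the class of $N\in\CO_\Lambda$ with $\amp(N)<a$. It is closed under shifts and quotients. By Sect.~\ref{Hecke}(b) it is also closed under the functors $T_s$.

Suppose that some $N\in\CS$ has a simple quotient. By Theorem \ref{simples}(1), $\CS$ then contains all simple objects. These are self-dual, so Lemma \ref{T}(3),(4) gives $H_a(\fn_w,-)=0$ on $\CO_\Lambda$ for all $w$. This contradicts Theorem \ref{restricted}.
\end{proof}

\section{Proof of Theorem \ref{restricted}}\label{proof restricted}

\ssec{}

The numbers $a_n(\la)$ enter through the rank of the Poisson structure at $\chi_\la$. The following computation is standard; cf. \cite{BD}, Sect. 3.7, and \cite{FG2}, Sect. 4.

\begin{lem}\label{rank}
For $n>0$, the pairing $\fz_n\times\fz_{-n}\to\BC$ given by $(z,y)\mapsto\{z,y\}(\chi_\la)$ has rank $r-a_n(\la)$.
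\end{lem}

\begin{proof}
Let $\nabla=t\partial_t+\ad X_\la$. The tangent space to $\on{Op}$ at $\chi_\la$ is $\cb((t))/\nabla\cn((t))$. The pairing $\on{Res}(u,v)\,dt/t$ identifies the cotangent space with
$$\{u\in\cg((t))\mid\nabla u\in\cb((t))\}/\cn((t)).$$
The Drinfeld-Sokolov bracket is, up to sign, the map between these spaces induced by $\nabla$.

Since $\ad p_{-1}$ is injective on $\cn$, the operator $\nabla$ is injective on $\cn((t))$. So the kernel of the induced map is isomorphic to the kernel of $\nabla$ on $\cg((t))$. Its graded pieces of degrees $\pm n$ have dimension $a_n(\la)=a_{-n}(\la)$. The differentials of the spaces $\fz_{\pm n}$ are the corresponding graded pieces of the cotangent space, and the lemma follows.
\end{proof}

\ssec{The upper bound}

Let $V=T_wM(\mu)$. By \eqref{Tor} and Lemma \ref{T}(3), we must show that $\on{Tor}_i^{\fZ^-}(V,\BC)=0$ for $i>a(\la)$.

Deform $M(\mu)$ to a Verma module over $\BC[\hslash]$ of level $-\check h+\hslash$. Apply to it the functors $N\mapsto{}^s(N[f^{-1}]/N)$ along a reduced word for $w$. At each step $f$ is injective modulo $\hslash$, because Verma modules are acyclic for all twisting functors. So the result $V_\hslash$ has no $\hslash$-torsion, and $V_\hslash/\hslash V_\hslash=V$.

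Let $z\in\fz_n$ with $n>0$, and let $\tilde z$ be a lift of the same weight. Since $z$ kills $V$, the operator $\hslash^{-1}\tilde z$ is defined on $V_\hslash$. It induces an operator $\partial_z$ on $V$ such that
$$[\partial_z,y]=\{z,y\}\quad\text{for }y\in\fZ^-.$$
The operator $\partial_z$ raises weights by $n\delta$, so it is locally nilpotent.

By Lemma \ref{rank}, for each $n>0$ we can choose $r-a_n(\la)$ elements of $\fz_{-n}$, together with elements of $\fz_n$ dual to them under the pairing. List all these pairs as $(y_1,z_1),(y_2,z_2),\dots$, with $n$ non-decreasing. For $j\leq k$ the element $\{z_k,y_j\}$ has weight $\geq0$. By Sect.~\ref{center action}, on $V$ we therefore have
$$[\partial_{z_k},y_j]=0\quad(j<k),\qquad[\partial_{z_k},y_k]=1.$$
Thus $\partial=\partial_{z_k}$ acts on $V/(y_1,\dots,y_{k-1})V$. If $y_ku=0$ in this quotient, then $y_k\partial^mu+m\partial^{m-1}u=0$ for all $m\geq1$, and descending induction gives $u=0$.

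Hence $y_1,y_2,\dots$ is a regular sequence on $V$. Adding $\sum_{n>0}a_n(\la)=a(\la)$ elements to it gives a system of free generators of $\fZ^-$. So $\on{Tor}^{\fZ^-}_\bullet(V,\BC)$ is the Koszul homology of $a(\la)$ commuting operators on $V/(y_1,y_2,\dots)V$. It vanishes above degree $a(\la)$.

\ssec{The lower bound}

Choose $\mu\in\Lambda$ such that $\nu=-\bar\mu-\rho$ satisfies $\langle\nu,\check\alpha\rangle\notin\BZ^{>0}$ for all $\alpha\in\Phi^+$. Put $X=p_{-1}+\nu$, which is conjugate to $X_\la$, and $\nabla=t\partial_t+X$. The construction in the next proof comes from the description of Miura fibers by horizontal Borel reductions in \cite{FG2}, Sect. 3.

\begin{lem}\label{Miura}
$\on{Tor}_i^{\fZ^-}(\pi_\mu,\BC)\neq0$ for some $i\geq a(\la)$.
\end{lem}

\begin{proof}
Let $Z$ be the fiber of $\on{Spec}\pi_\mu\to\on{Spec}\fZ^-$ over the origin. We first show that $\dim Z\geq a(\la)$. The space
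$$\bigoplus_{n>0}t^n\ker(n+\ad X)\subset t\cg[[t]]$$
is a nilpotent Lie algebra of dimension $a(\la)$. The corresponding unipotent group $A$ fixes $\nabla$.

Each $g\in A$ factors uniquely as $g=ub$, where $u\in\check N[[t]]$ and $b\in\check B^-[[t]]$ are both $1$ modulo $t$. Then $u^{-1}\nabla u=b\nabla b^{-1}$. The left side lies in $t\partial_t+p_{-1}+\cb[[t]]$, and the right side lies in $t\partial_t+\cb^-[[t]]$. So both equal $t\partial_t+p_{-1}+v$, with $v\in\ct[[t]]$ and $v_0=\nu$. This connection represents $\chi_\la$, and we obtain a morphism $A\to Z$.

This morphism is injective. Indeed, $v$ determines $u$, since the gauge action is free. So it determines $g$ modulo $A\cap\check B^-[[t]]$. The eigenvalues of $\ad X$ on $\cb^-$ are $0$ and $-\langle\nu,\check\alpha\rangle$ for $\alpha\in\Phi^+$. None of them is a negative integer, so this intersection is trivial.

Next, in degree $n$ the differential of the Miura map at $v=\nu$ is the map
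$$\ct\to\cb/(n+\ad X)\cn$$
of $r$-dimensional spaces. If $(n+\ad X)\xi\in\ct$ with $0\neq\xi\in\cn$, then the component of $\xi$ of greatest height is killed by $n+\ad\nu$. So the differential is bijective for all $n$ greater than some $n_0$. For these $n$ we may replace the coordinates of $v_n$, as generators of $\pi_\mu$, by the image of a basis of $\fz_{-n}$.

For $n\leq n_0$ the image of $\fz_{-n}$ involves only $v_1,\dots,v_{n_0}$. Hence $\on{Tor}^{\fZ^-}_\bullet(\pi_\mu,\BC)$ is the Koszul homology of $rn_0$ polynomials in $rn_0$ variables, with zero scheme isomorphic to $Z$. By depth sensitivity of the Koszul complex, its top non-zero degree is $rn_0-\on{codim}Z=\dim Z$.
\end{proof}

\ssec{}

Let $\fn_\infty=t^{-1}\fn[t^{-1}]$. The module $M(\mu)$ is free over $U(\fn_\infty)$ and over $\fZ^-$. Hence
$$H_i(\fn_\infty,\oM(\mu))\simeq\on{Tor}^{\fZ^-}_i\bigl(M(\mu)/\fn_\infty M(\mu),\BC\bigr).$$
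The $\fh$-weight space of weight $\bar\mu$ in $M(\mu)/\fn_\infty M(\mu)$ is a direct summand over $\fZ^-$. By the PBW theorem it is free of rank one over $U(t^{-1}\fh[t^{-1}])$.

Consider the composition $M(\mu)\to{\mathsf F}\otimes\pi_\mu\to\pi_\mu$, where the second map takes the coefficient of the vacuum vector of ${\mathsf F}$. By Theorem \ref{known}(2) it is $\fZ^-$-linear, kills $\fn_\infty M(\mu)$, and turns $h\otimes t^{-n}$ into multiplication by $-\langle v_n,h\rangle$. So it identifies the above summand with $\pi_\mu$. By Lemma \ref{Miura}, $H_i(\fn_\infty,\oM(\mu))\neq0$ for some $i\geq a(\la)$.

As in \cite{Ar}, write $\fn_\infty$ as the increasing union of the $\fn_w$, where $w$ runs over the powers of a suitable regular translation. Homology commutes with this union, so $H_i(\fn_w,\oM(\mu))\neq0$ for some $w$. The upper bound forces $i=a(\la)$. This proves Theorem \ref{restricted}.

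\section{Proof of Theorem \ref{simples}}\label{proof simples}

\ssec{}

Let $w_0$ be the longest element of the finite Weyl group.

\begin{lem}\label{w0}
For $N\in\CO_\Lambda$, we have $T_{w_0}N\neq0$ if and only if $N$ has a simple subquotient with anti-dominant highest weight.
\end{lem}

\begin{proof}
Here $\fn_{w_0}=\fn^-$. Each eigenspace $N_c$ of the loop rotation meets finitely many simple subquotients of $N$, and is finitely generated over the Noetherian domain $U(\fn^-)$. By \eqref{Chevalley}, the graded dual of its contribution to $T_{w_0}N$ is $\Hom_{\fn^-}(N_c,U(\fn^-))$. This is non-zero exactly when $N_c$ has positive rank over $U(\fn^-)$.

Rank is additive, so we may assume that $N=L(\mu)$. The top eigenspace is the simple $\fg$-module of highest weight $\bar\mu$. The others are quotients of its tensor products with finite-dimensional modules. So some eigenspace has positive rank if and only if the top one does. This happens if and only if the top one is a Verma module over $\fg$, that is, if and only if $\mu$ is anti-dominant.
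\end{proof}

\ssec{}\label{subquotients}

We first show that every simple object of $\CO_\Lambda$ is, up to shift, a {\em subquotient} of some $T_\bs L$. Let ${\mathsf K}'\subset{\mathsf K}$ be the $R$-span of the simple objects that occur in this way.

Order ${\mathsf K}$ by the multiplicities of simple objects. By Lemma \ref{T}(1), for every $N$ we have
$$0\leq(1+s)[N]=\bigl([N]-[L_1T_sN]\bigr)+[T_sN]\leq[N]+[T_sN].$$
If $L'$ is a simple subquotient of $N=T_\bs L$, then additivity gives
$$0\leq(1+s)[L']\leq(1+s)[N]\leq[N]+[T_sN].$$
Hence $s[L']\in{\mathsf K}'$, and ${\mathsf K}'$ is stable under $\hat W$.

Now we use that the level is critical. Translation by an element $\check\gamma$ of the coroot lattice multiplies $[M(\mu)]$ by $q^{\langle\bar\mu+\rho,\check\gamma\rangle}$. So the basis vectors $[M(\mu)]$ are eigenvectors of the lattice with pairwise distinct characters, and $W$ permutes their lines transitively. Thus ${\mathsf K}\otimes_R\on{Frac}(R)$ is an irreducible representation of $\hat W$. It follows that ${\mathsf K}'$ has full rank, so every simple object occurs.

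\ssec{Proof of part (1)}

Fix an anti-dominant $\mu_1\in\Lambda$, and let $Q_\fg$ be the root lattice of $\fg$. The set $W\cdot\bar\la\cap(w_0\cdot\bar\mu_1+Q_\fg)$ is a single orbit of an integral Weyl group. So it contains exactly one anti-dominant weight. Let $L_0$ be a simple object whose highest weight has this finite part.

By Sect.~\ref{subquotients}, some $N=T_\bs L$ has a shift of $L(\mu_1)$ as a subquotient. The $\fh$-weights of $N$ lie in one coset of $Q_\fg$, so those of $T_{w_0}N$ lie in $w_0\cdot\bar\mu_1+Q_\fg$. The module $T_{w_0}N$ is non-zero by Lemma \ref{w0}. It is finitely generated, so it has a simple quotient $L(\mu_2)$. By Lemma \ref{T}(2),
$$0\neq\Hom(T_{w_0}N,L(\mu_2))\simeq\Hom\bigl(N,(T_{w_0}L(\mu_2))^\vee\bigr).$$
So $\mu_2$ is anti-dominant by Lemma \ref{w0}, and $L(\mu_2)$ is a shift of $L_0$.

We have shown that, up to shift, $L_0$ is a quotient of some $T_\bs L$. Since $L_0$ does not depend on $L$, it is also a quotient of some $T_{\bs'}L'$ for any other simple $L'$, again up to shift. By Lemma \ref{T}(2) and the self-duality of simple modules, $L'$ is then a quotient of a shift of $T_{\bs''}L_0$, where $\bs''$ is $\bs'$ reversed. Part (1) follows by right exactness.

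\ssec{Proof of part (2)}

Let $\CT$ be the class of $N\in\CO_\Lambda$ such that $\Hom(N,\oM(\mu))=0$ for all $\mu\in\Lambda$. It is closed under shifts and quotients. We claim that it is closed under each $T_s$. By adjunction,
$$\Hom(T_sN,\oM(\mu))\simeq\Hom(N,j_{s,!}\star\oM(\mu)).$$
If $\langle\mu+\hat\rho,\check\alpha_s\rangle\notin\BZ^{>0}$, then $j_{s,!}\star\oM(\mu)\simeq\oM(s\cdot\mu)$ by \eqref{res Verma}. Otherwise $\oM(\mu)\simeq j_{s,!}\star\oM(s\cdot\mu)$. In that case, by Sect.~\ref{Hecke}(d), the complex $j_{s,!}\star\oM(\mu)$ is an iterated extension of $\oM(\mu)$, $\oM(\mu)[-1]$ and $\oM(s\cdot\mu)$. In both cases the Hom space vanishes for $N\in\CT$, which proves the claim.

Suppose that $L\in\CT$. By part (1), $\CT$ then contains $L(\mu)$ for an anti-dominant $\mu$, and hence it contains $T_{w_0}L(\mu)$. By Theorem \ref{known}(4), Lemma \ref{w0} and right exactness,
$$T_{w_0}L(\mu)\simeq T_{w_0}\oM(\mu).$$
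For $s\in W$ and $\mu'$ anti-dominant, \eqref{res Verma} shows that $T_s\oM(\mu')$ surjects onto a restricted Verma module with anti-dominant highest weight. That weight is $\mu'$ if $s$ is integral, and $s\cdot\mu'$ if not. By induction, $T_{w_0}\oM(\mu)$ surjects onto a restricted Verma module, so it is not in $\CT$. This is a contradiction.

Thus $L$ has a non-zero map to some $\oM(\mu)$, which is injective because $L$ is simple. This completes the proof of Theorem \ref{simples}, and hence of Theorem \ref{main}.

\section{Faithfulness}\label{faithfulness}

\ssec{}

We now prove Theorem \ref{faithful}. Let $\IC_{wP}$ be the simple $I^0$-equivariant D-module on $\Fl_P$ attached to the cell $IwP/P$. It is an iterated extension of shifts of objects $\pi_*j_{y,*}$. So the modules $H^i(\IC_{wP})$ lie in $\CO_\Lambda$.

\begin{lem}\label{singular}
If $\bar\la+\rho$ is singular, then $R\Gamma^\la(\IC_{wP})=0$ for some $w$.
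\end{lem}

\begin{proof}
Choose a translation $w$ such that, for all $\alpha\in\Phi^+$, the root $w^{-1}\alpha$ is not a root of $\fp$. Suppose that $L(\mu)$ is a subquotient of some $H^i(\IC_{wP})$. Since $w$ is a translation, $\bar\mu-\bar\la$ is an integral weight, so $\Phi_\mu=\Phi_\la$.

Let $\beta$ be a simple root of $\Phi_\la\cap\Phi^+$. If $\beta$ is not simple in $\Phi^+$, a simple root of $\Phi^+$ pairing positively with $\beta$ is non-integral, and its reflection lowers the height of $\beta$. Repeating this, we find $y\in W$, a product of successively non-integral simple reflections, such that $y\beta=\alpha_s$ is simple.

By Sect.~\ref{Hecke}(c), the corresponding convolution is a t-exact equivalence. It takes $\IC_{wP}$ to $\IC_{ywP}$, and $L(\mu)$ to $L(y\cdot\mu)$. The reflection $s$ is now integral, and the cell $IywP/P$ is open in its orbit under the minimal parahoric subgroup attached to $s$. So $\IC_{ywP}$ is equivariant for this subgroup, up to a character. Hence $L(y\cdot\mu)$ is $s$-integrable, which means that $\langle\bar\mu+\rho,\check\beta\rangle>0$.

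This holds for every $\beta$, so $\bar\mu+\rho$ is regular. But it is conjugate to $\bar\la+\rho$, a contradiction.
\end{proof}

If $\Gamma^\la$ is exact and faithful, the lemma shows that $\bar\la+\rho$ is regular. Then $a(\la)=\frac12|\Phi_\la|$, and Theorem \ref{main} gives $\Phi_\la=\Phi_P$.

\ssec{}

Conversely, assume that $\Phi_\la=\Phi_P$. By \eqref{pairing} and $P$-dominance, $\bar\la+\rho$ is regular. So $\Gamma^\la$ is exact by Theorem \ref{main}. Let us show that $\Gamma^\la(\IC_{wP})\neq0$ for all $w$.

We may take $w$ minimal in its coset. Then
\begin{equation}\label{inversions}
\langle\la+\hat\rho,\check\beta\rangle\notin\BZ^{\geq0}\quad\text{whenever }\beta>0\text{ and }w\beta<0.
\end{equation}
Indeed, by \eqref{pairing}, a positive real root with pairing in $\BZ^{\geq0}$ has the form $\gamma+n\delta$, where $\gamma$ is a positive root of the Levi subgroup and $n\geq0$. The element $w$ keeps such a root positive.

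By \eqref{inversions} and \eqref{Verma}, $j_{w,!}\star M(\la)\simeq M(w\cdot\la)$. We claim that the canonical map from this module to $T_wM(\la)$ is bijective in weight $w\cdot\la$. Write $w=sw'$ with $w'$ shorter, and put $\mu=w'\cdot\la$. The map factors as
$$j_{s,!}\star M(\mu)\to T_sM(\mu)\to T_sT_{w'}M(\la).$$
If $s$ is not integral, the first arrow is an isomorphism. If $s$ is integral, its kernel and cokernel are subquotients of $M(\mu)$ by Sect.~\ref{Hecke}(d), while $s\cdot\mu>\mu$ by \eqref{inversions}. In both cases it is bijective in weight $s\cdot\mu$.

The $s$-string of $M(\mu)$ through $\mu$ is irreducible over ${\mathfrak{sl}}_2$, again by \eqref{inversions}. By induction and equality of characters, $M(\mu)\to T_{w'}M(\la)$ is bijective on this string. Hence so is the second arrow, and the claim follows.

The kernel of $M(\la)\to M_P(\la)$ is the sum of the images of the $M(s\cdot\la)$, for $s$ in the Weyl group of $P$. The module $T_wM(s\cdot\la)$ has the character of $M(ws\cdot\la)$, and $ws\cdot\la<w\cdot\la$. So $T_wM(\la)\to T_wM_P(\la)$ is bijective in weight $w\cdot\la$. Therefore the map
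$$H^0(j_{w,!}\star M_P(\la))\to H^0(j_{w,*}\star M_P(\la))$$
is non-zero. It factors through $\Gamma^\la(\IC_{wP})$, so this module is non-zero.

\ssec{}

The passage to arbitrary D-modules is by averaging, as in \cite{FG1}, Sect. 9. Suppose that $\F\neq0$ and $\Gamma^\la(\F)=0$. We may assume that $\F$ is coherent and, after a translation, that its $!$-fiber at the base point of $\Fl_P$ is non-zero.

Let $\F'$ be the $*$-averaging of $\F$ with respect to $I^0$. The base point is fixed by $I^0$, so by base change $\F'$ also has a non-zero $!$-fiber there. Since $R\Gamma^\la$ commutes with convolution, $R\Gamma^\la(\F')=0$. By exactness, $\Gamma^\la$ kills every subquotient of every cohomology sheaf of $\F'$. One of these is some $\IC_{wP}$, which is impossible. This proves Theorem \ref{faithful}.

\end{document}
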